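\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title{Locally finite extensions with the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\parskip\medskipamount

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Corollary}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}
\maketitle

\begin{abstract}
We refine the $\mathbb{Z}_m$-homology covers used by Arzhantseva, Guentner and \v{S}pakula and by Khukhro, so that the associated wall metric has finite balls without any assumption on girth. We deduce that every finitely generated group is the quotient, by a locally finite normal subgroup, of a finitely generated group acting properly on a CAT(0) cube complex. In particular, the quotient of a group with the Haagerup property by its amenable radical can be an infinite group with property (T). We also obtain non-exact torsion groups with the Haagerup property in which the orders of elements grow arbitrarily slowly.
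\end{abstract}

\section*{Introduction}

The \emph{Haagerup property} is a weak form of amenability, expressed in terms of isometric actions.

\begin{definition}
An isometric action of a countable group $G$ on a metric space $(Y,d)$ is \emph{proper} if the set $\{g\in G: d(y,gy)\leq R\}$ is finite for all $y\in Y$ and $R>0$. The group $G$ has the \emph{Haagerup property} if it acts properly on a Hilbert space.
\end{definition}

Groups acting properly on CAT(0) cube complexes have this property, while infinite groups with property (T) do not; see \cite{CCJJV}. It implies the Baum--Connes conjecture with coefficients and $K$-amenability \cite{HK,Tu} and, for finitely generated groups, coarse embeddability into Hilbert space.

We are concerned with what remains of the property after dividing by an amenable normal subgroup $K$ of $G$. For two neighbouring notions nothing is lost:
\begin{align*}
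G \text{ amenable } &\Longleftrightarrow G/K \text{ amenable,}\\
G \text{ exact } &\Longleftrightarrow G/K \text{ exact.}
\end{align*}
Here exactness is equivalent to Yu's property A. It passes to $G/K$ because $C^*_r(G/K)$ is a quotient of $C^*_r(G)$; see \cite{BO} for these facts.

The Haagerup property is less stable. Let $\mathbb{F}$ be a free subgroup of finite index in $SL_2(\mathbb{Z})$. Then $\mathbb{Z}^2\rtimes\mathbb{F}$ does not have the property, although it is a quotient with abelian kernel of $\mathbb{Z}^2\wr\mathbb{F}$, which does \cite{CSV}. The groups of \cite{AT} give a similar example for coarse embeddability. However, the obstruction in $\mathbb{Z}^2\rtimes\mathbb{F}$ disappears on dividing by the \emph{amenable radical}, the largest amenable normal subgroup. This leads to the following question.
\begin{quote}
Does the Haagerup property pass to the quotient by the amenable radical? Does it at least prevent this quotient from being an infinite group with property (T)?
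\end{quote}
For connected Lie groups the answer is yes, by the classification in \cite{CCJJV}. For discrete groups, the question has to our knowledge remained open. We will show that the Haagerup property places no restriction on this quotient, apart from the triviality of its amenable radical.

Our starting point is the following construction.

\begin{definition}
Let $m\geq 2$. The \emph{$\mathbb{Z}_m$-homology cover} of a connected graph $X$ is the cover corresponding to the subgroup $[\pi_1(X),\pi_1(X)]\pi_1(X)^m$ of $\pi_1(X)$.
\end{definition}

Counting modulo $m$ how often a path crosses the lifts of each edge of $X$ gives an $\ell^1$ metric on this cover. It agrees with the graph metric below the girth of $X$, and this is the key to the next result, due to Arzhantseva, Guentner and \v{S}pakula for $m=2$ and to Khukhro in general.

\begin{thm}[\cite{AGS}, \cite{Khu}]
For every $m\geq 2$, the tower of iterated $\mathbb{Z}_m$-homology covers of a finite bouquet of circles coarsely embeds into Hilbert space.
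\end{thm}

Osajda applied the same construction to infinite Cayley graphs, and used it to show that certain free Burnside groups do not have property (T).

\begin{thm}[\cite{Osa1}]
Let $Q=F/N$ be an infinite group, where $F$ is free of finite rank, and let $m\geq2$. Then $F/[N,N]N^m$ acts on a CAT(0) cube complex with unbounded orbits.
\end{thm}

This action is not proper unless $N$ is trivial: a loop placed far from the base point crosses as few walls as one placed nearby. Proper actions have been obtained by using homology covers of graphs of large girth as small cancellation relators \cite{AO,Osa2}. In this paper we modify the cover itself, and obtain a proper action for every $Q$.

\begin{thm}
Every finitely generated group $Q$ is isomorphic to $G/K$, where $G$ is a finitely generated group acting properly on a CAT(0) cube complex and $K$ is a locally finite normal subgroup. If $Q$ is residually finite, then $G$ can be taken to be residually finite.
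\end{thm}

The kernel is locally nilpotent, and its nilpotency class on balls can be made to grow as slowly as one likes (Theorem \ref{Main}). On the other hand, it cannot be abelian when $Q$ is infinite and has property (T) (Proposition \ref{Abelian}). Thus neither the homology cover nor the wreath product construction above could give the result.

Taking $Q=SL_3(\mathbb{Z})$ answers both parts of the question in the negative. Other choices of $Q$ show that $K$-amenability and the Baum--Connes conjecture with coefficients do not pass to quotients by locally finite normal subgroups. Since $G$ is non-exact whenever $Q$ is, the theorem also turns \emph{any} finitely generated non-exact group into one with the Haagerup property; the first such groups were constructed in \cite{Osa2}. Finally, $G$ is a torsion group whenever $Q$ is. Coulon and Guirardel have announced in lectures a finitely generated non-amenable torsion group acting properly on a CAT(0) cube complex. We obtain such groups which are moreover non-exact, and whose element orders grow arbitrarily slowly.

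Several ingredients of the proof are classical. We use the expansion of Magnus \cite{Mag} with repeated letters discarded, as in Milnor's reduced free groups \cite{Mil}. Lemma \ref{Telescope} is a discrete form of Chen's formula for an iterated integral containing an exact form \cite{Che}. The idea that the set of edges on which the value of a path depends should be connected appears in work of Auinger, Bitterlich and Otto on finite inverse monoids \cite{ABO}. They achieve this for finite graphs by a different construction. We need a version for infinite graphs in which the group is locally finite.

Throughout, $m\geq 2$ is a fixed integer. Cube complexes are allowed to be infinite-dimensional.

\section*{Outline}

The $\mathbb{Z}_m$-homology cover records the signed number of times a path crosses each edge. The corresponding wall metric is, up to a constant, the number of edges for which this count is non-zero modulo $m$. If a path travels a long way, runs around a short loop and returns the way it came, then only the loop is recorded. In \cite{AGS} and \cite{Khu} there are no short loops, because the girth is large.

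Our cover also records the signed number of times a path crosses distinct edges $f_1,\dots,f_k$ \emph{in this order}. We keep one family of walls for each edge, so that the wall metric counts the edges which appear in some non-zero count. Only finitely many counts involve a given finite set of edges, and this makes the deck group locally finite.

The main point is that the journey to a distant loop is now visible. Suppose that a non-zero count involves an edge far from the base point, and consider a sphere separating the two. Insert an edge crossing this sphere into the sequence $f_1,\dots,f_k$ at a suitable place, and sum over all such edges. The sum telescopes to the original count, up to sign, and so some edge crossing the sphere also appears in a non-zero count. Hence a path which crosses few walls has all of its counts supported near the base point, and there are only finitely many possibilities for them.

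When the graph is a Cayley graph of $Q$, the cover is a Cayley graph of the required group $G$.

\section*{Covers and walls}

Let $X$ be a connected locally finite graph with edge set $E$, graph metric $d$ and base vertex $o$. Loops and multiple edges are allowed. We orient each edge $e$, from $e_-$ to $e_+$. We also fix integers
$$1\leq D_1\leq D_2\leq D_3\leq\cdots.$$
These will only serve to control the nilpotency class, and on a first reading they can all be taken to be $1$.

\begin{definition}
A \emph{string} is a finite, possibly empty, sequence $s=(f_1,\dots,f_k)$ of edges of $X$; the edges need not form a path. A \emph{block} of $s$ is a string formed by consecutive entries of $s$. The \emph{diameter} of a non-empty string is the diameter in $X$ of the set of endpoints of its entries. A string is \emph{admissible} if its entries are distinct and each of its blocks of length $j\geq 2$ has diameter at least $D_j$.
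\end{definition}

Strings form a basis of the free associative $\mathbb{Z}_m$-algebra on $E$, with concatenation as product. Every block of an admissible string is admissible, so the non-admissible strings span a two-sided ideal. Let $\mathcal{A}$ be the quotient ring. It is a free $\mathbb{Z}_m$-module on the admissible strings, among which are the empty string $1$ and the single edges.

For $A\subset E$, let $J_A$ be the span of the non-empty admissible strings with entries in $A$, and put $U_A=1+J_A$. We write $U$ for $U_E$.

\begin{Lemma}\label{Finite}
Let $A\subset E$ be finite, and suppose that all admissible strings with entries in $A$ have length at most $c$. Then $U_A$ is a finite nilpotent group of class at most $c$, whose exponent divides $m^c$. Consequently $U$ is a locally finite group, and $U_A$ is a subgroup for every $A\subset E$.
\end{Lemma}

\begin{proof}
The set $J_A$ is finite and closed under multiplication, and $J_A^{c+1}=0$. The geometric series therefore provides inverses in $U_A$. The subgroups $1+J_A^i$ form a central series of $U_A$. Its factors are isomorphic to the additive groups $J_A^i/J_A^{i+1}$, which have exponent dividing $m$. For the last statement, note that one can always take $c=|A|$, and that every finite subset of $U_A$ lies in $U_{A'}$ for some finite $A'\subset A$.
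\end{proof}

The \emph{content} $C(u)$ of $u\in U$ is the finite set of edges which occur in the admissible strings having non-zero coefficient in $u$. Thus
\begin{equation}\label{Content}
e\notin C(u)\iff u\in U_{E\setminus\{e\}}.
\end{equation}

Let $\gamma$ be a path of length $\ell$ in $X$, whose $i$th step crosses the edge $e_i$. Put $\sigma_i=1$ if this step follows the orientation of $e_i$, and $\sigma_i=-1$ otherwise. Define
$$\mu(\gamma)=(1+\sigma_1e_1)(1+\sigma_2e_2)\cdots(1+\sigma_\ell e_\ell)\in U.$$
Since $(1+e)(1-e)=1$ in $\mathcal{A}$, this depends only on the homotopy class of $\gamma$ relative to its endpoints. For any string $s=(f_1,\dots,f_k)$, put
$$I_\gamma(s)=\sum_{\substack{1\leq i_1<\dots<i_k\leq \ell\\ e_{i_1}=f_1,\ \dots,\ e_{i_k}=f_k}}\sigma_{i_1}\cdots\sigma_{i_k}\ \in\mathbb{Z}_m,$$
with the value $1$ for the empty string. Expanding the product shows that if $s$ is admissible, then $I_\gamma(s)$ is the coefficient of $s$ in $\mu(\gamma)$.

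We can now describe the cover $\widetilde{X}$. Its vertices are the pairs $(\mu(\gamma),v)$, where $\gamma$ is a path from $o$ to $v$. The lifts of an edge $e$ join $(u,e_-)$ to $(u(1+e),e_+)$. This is the regular cover given by the homomorphism $\mu:\pi_1(X,o)\rightarrow U$, so its deck group is locally finite. For vertices $x=(u,v)$ and $y=(u',v')$ of $\widetilde{X}$, define
$$d_W(x,y)=|C(u^{-1}u')|.$$
By \eqref{Content}, this is the number of edges $e$ for which $u$ and $u'$ lie in different left cosets of $U_{E\setminus\{e\}}$. These cosets are our walls. In particular $d_W$ is a pseudometric, and it is bounded above by the graph metric of $\widetilde{X}$.

If we discarded all strings of length at least $2$, then $\widetilde{X}$ would be the $\mathbb{Z}_m$-homology cover, and $d_W$ would agree with the metric $d_Q$ of \cite{Khu} up to a factor of $m/2$. The use of the longer strings comes from the following identity. For an integer-valued function $\phi$ on the vertices of $X$ and an edge $t$, write $\delta\phi(t)=\phi(t_+)-\phi(t_-)$.

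\begin{Lemma}\label{Telescope}
Let $\gamma$ be a path from $o$ to $v$ and let $s=(f_1,\dots,f_k)$ be a string, with $k\geq 0$. Suppose that for $1\leq j\leq k$, the function $\phi$ takes the same value $\phi_j$ at both endpoints of $f_j$. Put $\phi_0=\phi(o)$ and $\phi_{k+1}=\phi(v)$. Then for $0\leq j\leq k$,
$$\sum_{t\in E}\delta\phi(t)\,I_\gamma(f_1,\dots,f_j,t,f_{j+1},\dots,f_k)=(\phi_{j+1}-\phi_j)\,I_\gamma(s).$$
\end{Lemma}

\begin{proof}
Only the edges of $\gamma$ contribute to the sum. Fix indices $i_1<\dots<i_k$ appearing in the definition of $I_\gamma(s)$, and put $i_0=0$ and $i_{k+1}=\ell+1$. The terms on the left in which $f_1,\dots,f_k$ are crossed at these steps add up to
$$\sigma_{i_1}\cdots\sigma_{i_k}\sum_{i_j<i<i_{j+1}}\sigma_i\,\delta\phi(e_i).$$
The inner sum is the total change of $\phi$ along the part of $\gamma$ lying strictly between steps $i_j$ and $i_{j+1}$, and so it equals $\phi_{j+1}-\phi_j$. Summing over the choices of indices gives the identity.
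\end{proof}

The next proposition replaces the comparison of metrics below the girth in \cite{AGS} and \cite{Khu}. Put $\rho(n)=(4n+1)D_{n+1}$.

\begin{Prop}\label{Compare}
Let $\gamma$ be a path from $o$ to $v$, and let $n=|C(\mu(\gamma))|$. Then $v$ and the endpoints of all edges of $C(\mu(\gamma))$ lie in the ball of radius $\rho(n)$ about $o$.
\end{Prop}

\begin{proof}
Write $C=C(\mu(\gamma))$ and $R=D_{n+1}$. The edges of $C$ have at most $2n$ endpoints in total. Hence one of the $2n+1$ disjoint annuli
$$\{w: 2iR\leq d(o,w)<2(i+1)R\},\qquad 0\leq i\leq 2n,$$
contains none of them. Fix such an $i$ and put $r=(2i+1)R$, so that $1\leq r\leq\rho(n)$. Define $\phi(w)=0$ if $d(o,w)<r$, and $\phi(w)=1$ otherwise.

Call an edge $t$ a \emph{cut edge} if $\delta\phi(t)\neq 0$. A cut edge has an endpoint at distance exactly $r$ from $o$. By the choice of the annulus, this vertex is at distance at least $R$ from every endpoint of every edge of $C$. In particular no cut edge belongs to $C$, and so $\phi$ takes the same value at both endpoints of each edge of $C$.

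Let $s=(f_1,\dots,f_k)$ be an admissible string with $I_\gamma(s)\neq 0$. Its entries are distinct elements of $C$, so $k\leq n$. We claim that a string $s'$ obtained by inserting a cut edge $t$ at any place in $s$ is again admissible. Its entries are distinct, since $t\notin C$. A block of $s'$ which does not contain $t$ is a block of $s$. A block of length $j\geq 2$ which contains $t$ also contains an edge of $C$, and $j\leq n+1$, so its diameter is at least $R=D_{n+1}\geq D_j$. This proves the claim.

It follows that $I_\gamma(s')$ is the coefficient of $s'$ in $\mu(\gamma)$. This coefficient is zero, because $t\notin C$. The left-hand side in Lemma \ref{Telescope} therefore vanishes, and we obtain
$$(\phi_{j+1}-\phi_j)\,I_\gamma(s)=0\qquad\text{for }0\leq j\leq k.$$
As $\phi_{j+1}-\phi_j\in\{0,1,-1\}$ and $I_\gamma(s)\neq 0$, this forces $\phi_{j+1}=\phi_j$. Now $\phi_0=\phi(o)=0$, and so $\phi$ vanishes at $v$ and at the endpoints of $f_1,\dots,f_k$.

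Every edge of $C$ occurs in some such string $s$, so $\phi$ vanishes at its endpoints. Taking $s$ to be the empty string shows that $\phi(v)=0$, even when $C$ is empty. All these vertices are thus at distance less than $r$ from $o$.
\end{proof}

\begin{Prop}\label{Balls}
For every $n$, only finitely many vertices $x$ of $\widetilde{X}$ satisfy $d_W((1,o),x)\leq n$.
\end{Prop}

\begin{proof}
Let $B$ be the ball of radius $\rho(n)$ about $o$, and let $A$ be the set of edges with both endpoints in $B$. Both sets are finite, since $X$ is locally finite. The function $\rho$ is increasing, so by Proposition \ref{Compare} every such vertex lies in $U_A\times B$. This set is finite by Lemma \ref{Finite}.
\end{proof}

\section*{Group extensions}

We now apply the previous section to Cayley graphs. The following is a quantitative form of the theorem stated in the introduction.

\begin{Thm}\label{Main}
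Let $Q$ be a finitely generated group, and let $f:\mathbb{N}\rightarrow\{1,2,\dots\}$ be non-decreasing and unbounded. There exist a group $G$ with a finite generating set and a normal subgroup $K$ of $G$, such that $G/K\cong Q$ and the following hold.
\begin{enumerate}[(i)]
\item $G$ acts properly on a CAT(0) cube complex, and has the Haagerup property.
\item For every $r$, the elements of $K$ of word length at most $r$ in $G$ generate a finite nilpotent group of class at most $f(r)$, whose exponent divides $m^{f(r)}$. In particular, $K$ is locally finite.
\item If $Q$ is residually finite, then so is $G$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $S$ be a finite generating set of $Q$ and let $X$ be the Cayley graph, with $o=1$. It has an edge $e_{q,a}$ from $q$ to $qa$ for each $q\in Q$ and $a\in S$. For each $j$ there are only finitely many $r$ with $f(r)<j$, so we can choose the sequence $(D_j)$ in such a way that
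\begin{equation}\label{Choice}
f(r)<j\ \Longrightarrow\ D_j>2r.
\end{equation}

The left action of $Q$ on $X$ preserves orientations and distances, and hence admissibility. So $Q$ acts on $\mathcal{A}$ by ring automorphisms, and $q(U_A)=U_{qA}$. Let $G$ be the subgroup of $U\rtimes Q$ generated by the elements
$$\widetilde{a}=(1+e_{1,a},\,a),\qquad a\in S.$$
For $(u,q)\in U\rtimes Q$ we have
$$(u,q)\,\widetilde{a}=(u(1+e_{q,a}),\,qa).$$
Consequently, a word in the generators represents $(\mu(\gamma),q)$, where $\gamma$ is the path from $1$ in $X$ spelling this word and $q$ is its endpoint. The Cayley graph of $G$ is therefore $\widetilde{X}$. The projection $G\rightarrow Q$ is onto, and we let $K$ be its kernel.

\emph{Proof of (i).} We use the usual passage from a commensurated set to a cube complex; see for example \cite{Cor}. Let $\mathcal{H}$ be the set of pairs $(e,wU_{E\setminus\{e\}})$, with $e\in E$ and $w\in U$. The group $G$ acts on $\mathcal{H}$ by
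$$(u,q)\cdot(e,\,wU_{E\setminus\{e\}})=(qe,\;u\,q(w)\,U_{E\setminus\{qe\}}).$$
Let $M=\{(e,U_{E\setminus\{e\}}):e\in E\}$. For $g=(u,q)$, the set $gM$ consists of the pairs $(e,uU_{E\setminus\{e\}})$ with $e\in E$. By \eqref{Content},
$$|gM\,\triangle\,M|=2|C(u)|=2d_W(1,g)<\infty.$$
Hence $G$ acts isometrically on the affine Hilbert space $\mathbf{1}_M+\ell^2(\mathcal{H})$ by permuting coordinates, and
$$\|g\mathbf{1}_M-\mathbf{1}_M\|^2=2d_W(1,g).$$
This action is proper by Proposition \ref{Balls}. It preserves the set of functions $\mathcal{H}\rightarrow[0,1]$ which differ from $\mathbf{1}_M$ at only finitely many points. This set is a cube complex, namely an infinite-dimensional cube, and it is CAT(0) because it is convex in Hilbert space.

\emph{Proof of (ii).} Let $A$ be the set of edges with both endpoints in the ball of radius $r$ about $1$ in $X$. An element of $K$ of word length at most $r$ has the form $(\mu(\gamma),1)$, where $\gamma$ is a closed path with edges in $A$. It therefore lies in $U_A$. An admissible string of length $j\geq 2$ with entries in $A$ has diameter at most $2r$, so $D_j\leq 2r$, and $j\leq f(r)$ by \eqref{Choice}. Now apply Lemma \ref{Finite} with $c=f(r)$.

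\emph{Proof of (iii).} Let $g=(u,q)$ be non-trivial. If $q\neq1$, then $g$ survives in a finite quotient of $Q$. Suppose then that $u\neq 1$. Choose a finite quotient $Q'$ of $Q$ which is injective on a very large ball, and let $X'$ be its Cayley graph with respect to $S$. If the ball is large enough, the covering map $X\rightarrow X'$ is injective on $C(u)$ and preserves the distances between the endpoints of its edges.

Define $\mathcal{A}'$ and $U'$ from $X'$, using the same sequence $(D_j)$. The covering map does not increase distances, so it sends non-admissible strings to non-admissible strings. It therefore induces a ring homomorphism $\mathcal{A}\rightarrow\mathcal{A}'$, which is equivariant, and hence a homomorphism from $U\rtimes Q$ to the finite group $U'\rtimes Q'$. The admissible strings which occur in $u$ are sent to pairwise distinct admissible strings. Thus the image of $u$ is non-trivial.
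\end{proof}

Before giving applications, we show that some departure from abelian covers is unavoidable. The first half of the proof is a spectral measure argument of the kind used in \cite{CI}.

\begin{Prop}\label{Abelian}
Let $G$ be a finitely generated group with the Haagerup property, and let $K$ be an abelian normal subgroup such that $G/K$ has property (T). Then $G/K$ is finite.
\end{Prop}

\begin{proof}
We first show that every $k\in K$ has finite conjugacy class in $G$. Let $\varepsilon>0$. By the Haagerup property \cite{CCJJV}, there is a unitary representation $\pi$ of $G$ with a unit vector $\xi$ which is moved by less than $\varepsilon$ by $k$ and by each generator of $G$, and such that $\psi(g)=\langle\pi(g)\xi,\xi\rangle$ vanishes at infinity. Let $\nu$ be the probability measure on the dual group $\widehat{K}$ whose Fourier transform is $\psi|_K$.

The group $G/K$ acts on $\widehat{K}$, and $g\nu$ is the spectral measure of $\pi(g)\xi$. So $\|g\nu-\nu\|\leq 2\varepsilon$ for each generator $g$. Take a quasi-invariant probability measure $\lambda$ dominating $\nu$. In the associated representation of $G/K$ on $L^2(\widehat{K},\lambda)$, the unit vector $\sqrt{d\nu/d\lambda}$ is moved by at most $\sqrt{2\varepsilon}$ by each generator. By property (T), it is moved by at most $L\sqrt{\varepsilon}$ by every element, where $L$ does not depend on $\varepsilon$. It follows that $\|g\nu-\nu\|\leq 2L\sqrt{\varepsilon}$ for all $g\in G$, and hence that
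$$|\psi(g^{-1}kg)|\geq 1-\varepsilon-2L\sqrt{\varepsilon}.$$
Taking $\varepsilon$ small, we see that the conjugacy class of $k$ is finite.

Thus $K$ is an increasing union of finitely generated subgroups which are normal in $G$. By a theorem of Shalom \cite{Sha}, if $F/N$ has property (T), with $F$ free of finite rank, then so does $F/N_0$ for some $N_0\leq N$ which is the normal closure of a finite set. Hence $G/Z$ has property (T) for one of these subgroups $Z$. The centralizer $H$ of $Z$ has finite index in $G$, so $H/Z$ has property (T).

Put $P=[H,H]$. Groups with property (T) have finite abelianization, so $PZ$, and then $[P,P]Z$, have finite index in $H$. The centre of $H/[P,P]$ therefore has finite index, and by Schur's theorem $P/[P,P]$ is finite. Now $P$ is a central extension of the group $PZ/Z$, which has property (T). By Serre's theorem \cite[Theorem 1.7.11]{BHV}, such an extension has property (T) as soon as its abelianization is finite. As $P$ also has the Haagerup property, it is finite. So $G$ is amenable, and $G/K$ is finite.
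\end{proof}

We now return to the question asked in the introduction.

\begin{Corollary}
Every countable group is the quotient, by a locally finite normal subgroup, of a countable group acting properly on a CAT(0) cube complex. Moreover:
\begin{enumerate}[(i)]
\item there is a finitely generated residually finite group with the Haagerup property whose quotient by its amenable radical is $SL_3(\mathbb{Z})$;
\item neither $K$-amenability nor the Baum--Connes conjecture with coefficients passes to quotients by locally finite normal subgroups.
\end{enumerate}
\end{Corollary}

\begin{proof}
For the first statement, embed the given group in a finitely generated group $Q$, and take its preimage in the group $G$ of Theorem \ref{Main}.

For (i), take $Q=SL_3(\mathbb{Z})$. It is residually finite and has no non-trivial amenable normal subgroup, so $K$ is the amenable radical of $G$.

For (ii), recall that $G$ has both properties, for every $Q$ \cite{HK,Tu}. An infinite group with property (T) is not $K$-amenable \cite{Cun}, and there are finitely generated groups for which the Baum--Connes conjecture with coefficients fails \cite{HLS,Osa2}. Take these as $Q$.
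\end{proof}

For our last application, we use a theorem of Coulon and Gruber \cite{CG}: for every sufficiently large odd $n$, there is a finitely generated group of exponent $n$ whose Cayley graph contains a coarsely embedded expander. Such a group does not coarsely embed into Hilbert space, and so it is not exact.

\begin{Corollary}
Let $p$ be a sufficiently large prime, and let $h:\mathbb{N}\rightarrow\{1,2,\dots\}$ be non-decreasing and unbounded. There is a finitely generated non-exact $p$-group acting properly on a CAT(0) cube complex, in which every element of word length $r$ has order at most $p^2h(r)$.
\end{Corollary}

\begin{proof}
Let $Q$ be a finitely generated non-exact group of exponent $p$. Apply Theorem \ref{Main} with $m=p$ and
$$f(t)=\max\{1,\lfloor\log_p h(\lfloor t/p\rfloor)\rfloor\}.$$
Since $K$ is amenable and $Q$ is not exact, $G$ is not exact. If $g\in G$ has length $r$, then $g^p$ lies in $K$ and has length at most $pr$. The order of $g^p$ therefore divides $p^{f(pr)}$, which is at most $p\,h(r)$.
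\end{proof}

In particular, these groups are non-amenable, have the Haagerup property and contain no free subgroups. Our method does not allow $h$ to be bounded, and we do not settle whether an infinite finitely generated group of finite exponent can have the Haagerup property.

\end{document}
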